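\documentclass{amsart}
\usepackage{amssymb,stmaryrd}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\Qp}{\overline{\mathbf Q}_p}\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}\newcommand{\cW}{\mathcal W}\newcommand{\cV}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Iw}{\mathrm{Iw}}\newcommand{\HT}{\mathrm{HT}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\newcommand{\fr}{\mathfrak r}\newcommand{\fp}{\mathfrak p}\newcommand{\fm}{\mathfrak m}

\begin{document}
\title[Adjoint Selmer groups of regular representations]{On the vanishing of adjoint Bloch--Kato Selmer groups of regular geometric Galois representations}
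\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\rho$ be a geometric $p$-adic Galois representation of a totally real or CM field $F$, with distinct Hodge--Tate weights satisfying Hodge symmetry. We show that $H^1_f(F,\ad\rho)=0$ if $\rho$ is irreducible over $F(\zeta_{p^\infty})$, subject to one further local condition when $F$ is imaginary and contained in $F^+(\zeta_{p^\infty})$. The representation is not assumed to be automorphic or self-dual, and there is no hypothesis on its reduction modulo $p$. This generalizes a theorem of Thorne.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{Context.} Let $F$ be a number field, and let $\rho:G_F\to\GL_n(\Qp)$ be irreducible and geometric, that is, finitely ramified and de Rham above $p$. The conjectures of \cite{FM,BK} imply that $H^1_f(F,\ad\rho)=0$. When $\rho$ is automorphic, one can hope to prove this by tracing a non-zero class back to a failure of semisimplicity of Hecke operators.

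Kisin \cite{Kis04} and Allen \cite{All} did so under hypotheses on the residual representation, which Newton and Thorne \cite{NT} removed. Thorne \cite{Tho22} then treated every representation attached to a polarizable, regular algebraic, cuspidal automorphic representation over a CM field, provided that it is irreducible over $F(\zeta_{p^\infty})$. His theorem concerns the direct summand $H^1_f(F^+,\ad\rho)$ of the Selmer group. Recently A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW1}, building on \cite{AC}, proved the vanishing of the whole group without polarizability, assuming that $\rho(G_{F(\zeta_{p^\infty})})$ is enormous and that $\rho$ is pure at every finite place.

All of these theorems start from an automorphic representation. To apply them to a given $\rho$ one needs a potential automorphy theorem. In general rank, those of \cite{BLGGT,ACC,Qian} require a large residual image and restrictive conditions at $p$, or else a compatible system. (For recent progress in rank two, see \cite{Tho26,DT}.)

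\textbf{Results.} We prove a vanishing theorem in which neither automorphy nor polarizability is assumed. Let $F$ be totally real or CM, with complex conjugation $c$. Call $\rho$ \emph{regular} if each multiset $\HT_\tau(\rho)$ has $n$ distinct elements, and \emph{Hodge symmetric} if there is an integer $w$ with $\HT_{\tau c}(\rho)=w-\HT_\tau(\rho)$ for all $\tau:F\to\Qp$. Realizations of pure motives are Hodge symmetric, and so are polarizable geometric representations.

\begin{introthm}\label{A}
Let $F$ be a totally real or CM field, let $p$ be any prime, and let $\rho:G_F\to\GL_n(\Qp)$ be a geometric representation. Suppose that:
\begin{enumerate}
\item $\rho$ is regular and Hodge symmetric.
\item $\rho|_{G_{F(\zeta_{p^\infty})}}$ is irreducible.
\item If $F$ is imaginary and $F\subset F^+(\zeta_{p^\infty})$, then for each finite place $v$ the monodromy operators of $\rho$ at $v$ and $v^c$ have the same Jordan type.
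\end{enumerate}
Then $H^1_f(F,\ad\rho)=0$.
\end{introthm}

Condition (3) is empty if $F$ is totally real or $p$ is unramified in $F$, and it holds whenever $\rho$ is polarizable. Thus Theorem \ref{A} contains \cite[Theorem A]{Tho22}. For imaginary $F$, Poitou--Tate duality turns it into the formula $\dim H^1_f(F,\ad\rho(1))=n[F^+:\Q]-1$.

The theorem falls short of the full conjecture in regular weight, which would assume only that $\rho$ is irreducible. We use Hodge symmetry and (3) to find an automorphic representation with the local invariants of $\rho$, and (2) to find Taylor--Wiles places. We have not been able to remove these conditions.

Here is the strategy. After extending $F$, we find a tensor multiple $r_1$ of $\rho$ which is congruent modulo the maximal ideal to a polarizable automorphic representation $r_0$. Given a Selmer class for $r_1$, we join $r_0$ to the corresponding first order deformation of $r_1$ by an irreducible family, ramified at Taylor--Wiles places. The Calegari--Geraghty method \cite{CG} shows that the family is automorphic near $r_0$, and hence everywhere. At the other end, semisimplicity forces the class to vanish.

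Three constructions make this possible. Locally at $p$, we connect representations through families of $B_{dR}^+$-lattices, which we approximate by lattices coming from filtrations. Globally, we realize a family modulo a fixed power of $p$ by extending the field, and lift it by Newton's method. Finally, at a Taylor--Wiles place we ask that a generator of inertia act as $1+y\Phi$, where $\Phi$ is the image of Frobenius. This replaces the parahoric condition of \cite{Tho22}. It involves no choice of eigenvalue, so it can be imposed along the whole family.

Several ideas are borrowed. Lifting with obstructions of bounded exponent is in the spirit of \cite{FKP}, and our use of Moret-Bailly's theorem follows \cite{Cal}. Tensoring with auxiliary representations is a variant of Harris's trick, as used in \cite{BLGGT}. The last step is modelled on the treatment of nilpotent ideals in \cite{AC}. Our one input concerning torsion classes is the local-global compatibility of \cite{AHTW1,AHTW2}, recalled as Theorem \ref{LGC}.

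\textbf{Organization of this paper.} The three constructions occupy \S\S\ref{local}, \ref{global} and \ref{hecke}. In \S\ref{patching} we combine them by patching. In \S\ref{main} we construct $r_0$ and $r_1$, and prove Theorem \ref{A}.

\textbf{Notation.} We write $\epsilon$ for the cyclotomic character and $F_\infty=F(\zeta_{p^\infty})$. The coefficient field $E/\Q_p$, with integers $\cO$ and uniformizer $\varpi$, is enlarged when necessary. We fix $\iota:\Qp\cong\mathbf C$, and follow \cite{BLGGT} for polarizations and compatible systems.

A finite extension of totally real, or of CM, fields is \emph{admissible} if it does not change the joint image of the representations under discussion, $\epsilon$ included. These images have open Frattini subgroups, so linear disjointness from one finite extension is enough. There are soluble admissible extensions with arbitrarily large completions at any finite set of finite places. Restriction to a finite extension is injective on $H^1_f$. We use two standard results.
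\begin{itemize}
\item[(MB)] \cite[Proposition 2.1]{HSBT}. Take a smooth geometrically connected variety over a totally real field, with non-empty open sets of local points at finitely many places, including the real ones. It has a point in these sets over an admissible extension split at these places. At finitely many further places one may prescribe non-empty Galois-stable open sets of points over the algebraic closure.
\item[(PA)] \cite[Theorem 2.1]{PT}. A pure, regular, totally odd polarized weakly compatible system over a CM field, having an irreducible member, becomes cuspidal automorphic over an admissible extension.
\end{itemize}

\section{Families of local Galois representations}\label{local}

Let $K/\Q_l$ be finite. If $l=p$, all representations of $G_K$ are assumed de Rham; if $l\ne p$, ``semistable'' means that inertia acts unipotently. The \emph{type} of a representation consists of the Jordan type of its monodromy operator and, if $l=p$, its labelled Hodge--Tate weights. We freely replace $K$ by finite extensions.

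A \emph{family} is a continuous representation over a reduced connected affinoid, whose fibres are semistable of a common type. Let $\sim$ be the equivalence relation generated by being, over a finite extension of $K$, two fibres of one family. It respects direct sums and tensor products. Characters of the same type are equivalent: their ratio becomes unramified, with Frobenius value close to $1$, and we interpolate this value linearly.

\begin{lemma}\label{tangent}
Suppose that $V_0\sim V_1$. Fix bases, and a cocycle $\xi$ with class in $H^1_f(K,\ad V_1)$. After enlarging $K$, there is a family over a smooth geometrically connected affinoid $\operatorname{Sp}A$ which specializes to $V_0$ and $(1+T\xi)V_1$ along homomorphisms $A\to E$ and $A\to E[T]/(T^2)$.
\end{lemma}
\begin{proof}
Take a sequence of families from $V_0$ to $V_1$, inserting families of conjugates to account for changes of basis. Enlarge $K$ so that all of them are trivial modulo $p$. They then map to the rigid space $Z$ of semistable liftings, of the given type, of the trivial residual representation. So $V_0$ and $V_1$ lie on one connected component of $Z$.

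The space of pairs $(\Phi,N)$ of Frobenius and monodromy operators with $N$ in a fixed orbit is smooth, since $\Phi$ ranges over a torsor under the centralizer of $N$. Hence $Z$ is smooth; for $l=p$ we use the formal smoothness of the passage to $(\varphi,N)$-modules \cite[\S\S3.2--3.3]{Kis08}. The condition on $\xi$ implies that $(1+T\xi)V_1$ is semistable with monodromy operator conjugate to a constant, so it is a tangent vector to $Z$.

Now $Z$ is Zariski open in a closed subspace of an open polydisc. Remove from our component the zeros of a function which vanishes on its Zariski boundary but not at $V_0,V_1$. What remains is connected and is an increasing union of affinoids, one of which has a connected component containing both points.
\end{proof}

\begin{theorem}\label{connect}
Let $V_0,V_1$ have the same type. If $l\ne p$, then $V_0\sim V_1$. If $l=p$, then for all sufficiently large $M$ we have
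\[ V_0\otimes(\chi\oplus\chi')\sim V_1\otimes(\chi\oplus\chi') \]
whenever $\chi,\chi'$ are characters with opposite weights, and $\chi$ has weight $M$ at half of the embeddings of $K$ and $-M$ at the others.
\end{theorem}

For $l\ne p$, choose bases in which the monodromy operators agree, enlarge $K$ until both representations are trivial modulo $p$, and interpolate linearly between the two images of a Frobenius lift. In the rest of this section $l=p$.

Let $C=\mathbf C_p$. A \emph{curve} will mean an affinoid $\operatorname{Sp}A$ over $E$ obtained from the closed unit disc, with coordinate $z$, by removing finitely many open discs containing neither $0$ nor $1$. To \emph{shrink} it is to remove more such discs. The ring $C\ho_EA$ is a principal ideal domain, and any element of it which is non-zero at $0$ and $1$ becomes a unit after shrinking. For any affinoid algebra $A$ put
\[ B_A^+=\varprojlim_j(B_{dR}^+/t^j)\ho_{\Q_p}A,\qquad B_A=B_A^+[1/t], \]
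\[ B_{cr,A}=(B^+_{\max}\ho_{\Q_p}A)[1/t],\qquad B_{e,A}=B_{cr,A}^{\varphi=1}. \]
For a curve, $B_A^+$ is a product, over the embeddings of $E$ in $C$, of Noetherian domains in which $t$ is prime. Elementary divisors and exponents of $t$ are understood factor by factor. The fundamental exact sequence gives $B_{e,A}\cap B_A^+=A$. We also use that $\Qp$ is dense in $B_{dR}^+$ \cite{Col}, and that $B_{e,E}$ is a principal ideal domain whose residue fields are untilts of $C^\flat$ \cite{FF}.

Let $u=[p^\flat]$ and fix a nilpotent $N\in M_n(E)$. A \emph{period matrix} over $A$ is a matrix $P=\exp(N\log u)Y$, where $Y\in\GL_n(B_{cr,A})$ and $\varphi(Y)=\Phi Y$ for some $\Phi\in\GL_n(A)$ with $\Phi N=pN\Phi$. Period matrices are stable under right multiplication by $\GL_n(B_{e,A})$, and $P^{-1}g(P)$ lies in this group for $g\in G_K$. Suppose that
\begin{equation}\label{filtered}
P=k\,t^\nu k',\qquad k\in\GL_n(K\otimes_{\Q_p}A),\quad k'\in\GL_n(B_A^+),
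\end{equation}
with $t^\nu$ diagonal. Then, for $K$ large, $P^{-1}g(P)$ lies also in $\GL_n(B_A^+)$, hence in $\GL_n(A)$. This defines a family, whose filtered $(\varphi,N)$-module is given by $\Phi,N,k,\nu$, and whose type is determined by $N$ and $\nu$.

Conversely, every semistable representation arises in this way with $A=E$. Indeed its $(\varphi,N)$-module descends from $K_0\otimes E$ to $E$: take an $f$-th root of the linear map $\varphi^f$, choosing the roots of its eigenvalues compatibly with multiplication by $p^f$.

\begin{lemma}\label{open}
Fix $n$ and $h\ge1$. There is $\delta>0$, independent of the curve, with the following property. Let $g\in\GL_n(B_A)$ have determinant in $(B_A^+)^\times$, suppose that $t^hg^{\pm1}$ are integral, and suppose that $g-1$ has norm $<\delta$ in $\mathcal M=M_n(t^{-h}B_A^+/t^hB_A^+)$. Then $g\in\beta\,\GL_n(B_A^+)$ for some $\beta\in\GL_n(B_{e,A})$ which equals $1$ at every point where $g$ does.
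\end{lemma}
\begin{proof}
We use the supremum norm on $A$. Choose a continuous linear section $(\pi_e,\pi_+)$ of the surjection of Banach spaces
\[ (B_e\cap t^{-h}B_{dR}^+)\oplus B_{dR}^+/t^{2h}\to t^{-h}B_{dR}^+/t^hB_{dR}^+, \]
and extend it $A$-linearly. The endomorphism $x\mapsto\pi_e(x)+g\pi_+(x)$ of $\mathcal M$ is close to the identity, so takes the value $1-g$ at a unique $x$, which is small. Put $\beta=1-\pi_e(x)$. Then $\beta\equiv g(1+\pi_+(x))$ modulo $t^h$, so $g^{-1}\beta$ is integral. Hence $\det\beta\in B_{e,A}\cap B_A^+=A$. It is close to $1$, so is a unit.
\end{proof}

\begin{lemma}\label{SL}
For $g\in\SL_n(B_{e,E})$ there is a curve, and an element of $\SL_n(B_{e,A})$ with values $1$ and $g$ at $z=0$ and $z=1$.
\end{lemma}
\begin{proof}
The $g$ with this property form a subgroup containing the elementary matrices. As $B_{e,E}$ is a principal ideal domain, we may assume that $n=2$ and that $g$ has first row $(a,b)$ with $b\ne0$. Put $a_z=1+z(a-1)$. It suffices to make $a_z$ a unit modulo $b$. For then $(a_z,b)$ is the first row of an element of $\SL_2(B_{e,A})$ whose end values differ from $1$ and $g$ by products of elementary matrices.

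We can treat each prime factor $b'$ of $b$ separately; let $C'$ be its residue field. The Banach spaces $B_{e,E}\cap t^{-h}B_E^+$ map continuously onto $C'$ for $h\ge1$, so $B_{e,A}/b'=C'\ho_EA$. The image of $a_z$ has at most one zero $\zeta\in C'$, and $\zeta\ne0,1$. Since $C'$ has the same value group and residue field as $\Qp$, the point $\zeta$ lies in an open disc with algebraic centre which contains neither $0$ nor $1$. Remove this disc and its conjugates.
\end{proof}

\begin{lemma}\label{periods}
After an unramified twist of $V_1$, there is a period matrix $P$ over a curve such that $P(0)$ and $P(1)$ are of the form \eqref{filtered} and give $V_0$ and $V_1$.
\end{lemma}
\begin{proof}
Choose period matrices $P_0,P_1$ for $V_0,V_1$ with the same $N$. Then $\Phi_1\Phi_0^{-1}$ lies in the connected group $Z_{\GL_n}(N)$, and its determinant is a unit by weak admissibility. After twisting, it lies in the identity component of $Z_{\SL_n}(N)$, hence in a Borel subgroup of this component. We can therefore join $\Phi_0$ to $\Phi_1$ by a matrix $\Phi$ over a curve, with constant determinant and $\Phi N=pN\Phi$.

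We now solve $\varphi(Y)=\Phi Y$. A constant scalar factor of $\Phi$ is accounted for by the period of a crystalline character. So, after shrinking, we may assume that $\Phi=\prod_{i=1}^r(1+a_iE_i)$, with $E_i$ off-diagonal matrix units. Choose $h$ such that the $p^ha_i$ are topologically nilpotent, and put
\[ \omega=p-u^p,\qquad \Psi=\prod_i(\omega^h+T_iE_i)\in M_n(A_{\inf}[T_1,\dots,T_r]). \]
Each operator $\varphi-\omega^j$ is surjective on $A_{\inf}$, as one checks modulo $p$. Hence there is $y\in A_{\inf}\setminus pA_{\inf}$ with $\varphi(y)=\omega y$. Solving coefficient by coefficient, we find $Y_1\in M_n(A_{\inf}\llbracket T_i\rrbracket)$ with constant term $y^{hr}$ and $\varphi(Y_1)=\Psi Y_1$. The series $y^{-nhr}\det Y_1$ is $\varphi$-invariant, so lies in $\Z_p\llbracket T_i\rrbracket^\times$.

Substitute $T_i=p^ha_i$, so that $\Psi\equiv\Psi_0:=p^{hr}\Phi$ modulo $u^p$. As $u/p$ is power bounded, the limit
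\[ Y_2=\lim_j\Psi_0^{-j}\varphi^{j-1}(\Psi)\cdots\varphi(\Psi)\Psi \]
exists in $M_n(B_{\max}^+\ho A)$. We have $\varphi(Y_2)\Psi=\Psi_0Y_2$ and $\det Y_2=\lambda^{nhr}$, where $\lambda=\prod_{j\ge0}\varphi^j(\omega/p)$. Also $\varphi(\lambda y)=p\lambda y$ and $y=(p-u)\varphi^{-1}(y)$, so $\lambda y\in\Q_p^\times t$. Thus $Y=t^{-hr}Y_2Y_1$ is an invertible solution.

This gives a period matrix $P$, which we normalize by $P(0)=P_0$. The order of $\det P$ in $t$ is constant on the curve. As $V_0,V_1$ have the same weights, $P(1)^{-1}P_1\in\GL_n(B_{e,E})$ therefore has determinant in $E^\times$. Rescale the basis of $V_1$ and apply Lemma \ref{SL}.
\end{proof}

The elementary divisors of this $P$ may be larger in the interior of the curve than at its ends. We correct this using the convolution resolution of an affine Schubert variety. Let $\nu$ be a partition with at most $n$ parts, and let $(d_1,\dots,d_r)$ be its transpose. A \emph{chain} for $P\in\GL_n(B_A)$ is a sequence
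\[ L_0=(B_A^+)^n\supset L_1\supset\dots\supset L_r=PL_0 \]
with $L_{i-1}/L_i$ free of rank $d_i$ over $B_A^+/t$. Choosing adapted bases, we get a factorization $P=k_0t_1k_1\cdots t_rk_r$, where $k_i\in\GL_n(B_A^+)$ and $t_i=\operatorname{diag}(t1_{d_i},1_{n-d_i})$.

\begin{lemma}\label{chains}
\begin{enumerate}
\item If the elementary divisors of $P$ over the localization of $B_A^+$ at $(t)$ are $\le\nu$ in the dominance order, then $P$ has a chain.
\item Any two chains for $P\in\GL_n(B_E)$ are linked by finitely many steps, each passing between the fibres at $s=0$ and $s=1$ of a chain for the constant matrix $P$ over $E\langle s\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over the localization we can diagonalize $P$, and the Gale--Ryser theorem gives a chain of diagonal lattices. Intersect it with $L_0$. The successive quotients are finitely generated and torsion-free over a principal ideal domain, which proves (1).

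For (2), choose a basis of $L_0$ in which the upper triangular group preserves $PL_0$. The subspace $L_1/tL_0$ is the translate, by an upper triangular $b$, of a coordinate subspace. Unless the latter is $\langle e_1,\dots,e_{n-d_1}\rangle$, it contains $e_j$ but not $e_i$ for some $i<j$. Apply $b(1+(s^{-1}-1)E_{ij})b^{-1}$ to the chain, and extend over the disc as in (1). At $s=1$ we have the original chain. At $s=0$ the vector $e_j$ has been replaced by $e_i$. After finitely many steps both chains have the same $L_1$, and we conclude by induction on $r$.
\end{proof}

\begin{lemma}\label{glue}
Let $P$ be a period matrix over a curve, and let $P'=P(1)b$, where $b\in\GL_n(B_{e,E\langle s\rangle})$ and $b(0)=1$. Suppose given chains for $P$ and $P'$ which agree at $z=1$, $s=0$. After shrinking, there is a period matrix with a chain whose fibres at $0$ and $1$ are $P(0)$ and $P'(1)$, with their chains.
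\end{lemma}
\begin{proof}
Changing the adapted bases by constant matrices, we can choose factorizations $(k_i)$, $(k_i')$ with $k_i(1)=k_i'(0)$. Over $A\langle s\rangle$, let $Q$ be the matrix with factors $k_i(z)k_i(1)^{-1}k'_i(s)$, and put $g=(P(z)b(s))^{-1}Q$. Then $\det g$ is an integral unit, and $g-1$ is divisible by $s(1-z)$.

For small $\eta\in E^\times$, remove the disc $|1-z+\eta z|<|\eta|$ and substitute $s=\eta z/(1-z+\eta z)$. Then $|s|\le1$ and $|s(1-z)|=|\eta z(1-s)|\le|\eta|$, while $s=z$ at $z=0,1$. For small enough $\eta$, Lemma \ref{open} applies to $g$. The period matrix $Pb\beta$ spans the same lattice as $Q$, and has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{connect}]
The weights of $\chi$ sum to zero. Up to equivalence, we may therefore assume that $\chi'=\chi^{-1}$ and that $\chi$ has a period $x\in B_{e,E}^\times$, of order $\pm M$ in each factor. The matrix
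\[ h(s)=\begin{pmatrix}sx&1-s\\(s-1)(2s+1)&s(3-2s)x^{-1}\end{pmatrix} \]
has determinant $1$, with $h(0)\in\SL_2(\Z)$ and $h(1)=\operatorname{diag}(x,x^{-1})$.

Take $P$ as in Lemma \ref{periods}, and let $\mu$ be the elementary divisors at its ends. Those of $P(j)\otimes h(1)$ are $\nu=(\mu+M,\mu-M)$. The generic elementary divisors of $P(j)\otimes h(s)$ are also $\nu$, and those of $P\otimes h(0)$ are $\le\nu$ once $M$ is large. After a Tate twist $\nu\ge0$, and all three matrices have chains. Using Lemmas \ref{chains}(2) and \ref{glue} repeatedly at each end of $P\otimes h(0)$, we obtain a period matrix $Q$ over a curve, with a chain, such that $Q(j)=P(j)\otimes h(1)$ for $j=0,1$.

The factorization of $Q$ shows that its $i\times i$ minors are divisible by $t^{m_i}$, where $m_i$ is the sum of the $i$ smallest entries of $\nu$. This is sharp at both ends. After multiplication on both sides by generic rational matrices, it is sharp there for the leading minors. Shrink so that these are $t^{m_i}$ times units. Gaussian elimination then gives $Q=kt^\nu k'$ with $k,k'\in\GL_{2n}(B_A^+)$.

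Let $k_j\in\GL_{2n}(K\otimes E)$ describe the filtration of $V_j\otimes(\chi\oplus\chi')$. Then $k(j)=k_j\pi_j$ with $t^{-\nu}\pi_jt^\nu$ integral. Shrinking, replacing $k$ by $k((1-z)\pi_0+z\pi_1)^{-1}$ and adjusting $k'$, we may assume that $k(j)=k_j$. By the density of $\Qp$ in $B_{dR}^+$, we can enlarge $K$ and approximate $k$ by $\tilde k\in\GL_{2n}(K\otimes A)$. A correction linear in $z$ ensures that $\tilde k(j)=k_j$. Apply Lemma \ref{open} to $Q^{-1}\tilde kt^\nu k'$. The period matrix $Q\beta$ has the form \eqref{filtered}, and gives the required family.
\end{proof}

\section{Galois deformation theory}\label{global}

Let $F$ be an imaginary CM field, and let $S$ be a finite set of finite places containing those above $p$. Let $\Lambda$ be a flat complete Noetherian local $\cO$-algebra with the residue field of $\cO$, and let $I\subset\Lambda$ be an ideal. Fix an integer $\kappa\ge0$ and put $h=4\kappa+1$.

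An \emph{approximate family} is a continuous representation $r:G_{F,S}\to\GL_n(\Lambda/p^{2h}I)$ with finite image modulo $p^h$, together with liftings $r_v:G_{F_v}\to\GL_n(\Lambda)$ for $v\in S$, such that:
\begin{itemize}
\item[(a)] The $\Lambda$-span of $r(G_{F_\infty})$ in $M_n(\Lambda/p^h)$ contains $p^\kappa M_n(\Lambda/p^h)$.
\item[(b)] There is $\gamma\in G_F$ with $r(\gamma)$ scalar and $v_p(\epsilon(\gamma)-1)\le\kappa$.
\end{itemize}
Given $\sigma_1,\dots,\sigma_k\in G_{F_\infty}$, the Chebotarev theorem provides a \emph{Taylor--Wiles sequence} $Q_M=\{v_{M,1},\dots,v_{M,k}\}$. By this we mean places outside $S$ of degree one, with distinct residue characteristics tending to infinity with $M$, and with Frobenius lifts $\phi_{M,i}$ tending to $\sigma_i$ in $G_{F,S}$. Their norms tend $p$-adically to $1$. Let $\tau_{M,i}$ generate the pro-$p$ quotient of inertia. We often omit the index $M$.

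\begin{prop}\label{lift}
There is a finite quotient of $G_{F,S}$ with the following property. Suppose that the $\sigma_i$ exhaust the image of $G_{F_\infty}$ in it. Then for each $m$, and all large $M$, there are $y_i\in p^hI$ and a representation $r_M:G_{F,S\cup Q_M}\to\GL_n(\Lambda/p^mI)$ such that $r_M\equiv r$ modulo $I$, the restriction of $r_M$ at each $v\in S$ is conjugate to $r_v$, and
\begin{equation}\label{TW} r_M(\tau_i)=1+y_i\,r_M(\phi_i). \end{equation}
\end{prop}
\begin{proof}
Let $W=M_n(I/p^hI)$ with the adjoint action, and let $W^*=M_n((I/p^hI)^\vee)(1)$ be its Cartier dual. Put $L_v=0$ for $v\in S$. For $v=v_i$, let $L_v\subset H^1(F_v,W)$ consist of the classes whose value on $\tau_i$ lies in $(I/p^hI)\,r(\phi_i)$.

The module $W^*$ has exponent $p^h$ and a finite splitting field, so all cocycles $G_{F,S}\to W^*$ factor through one finite quotient. This is the quotient we take, enlarged so that $r\bmod p^h$ factors through it. For large $M$, the dual Selmer group consists of the classes $[x]\in H^1(G_{F,S},W^*)$ such that
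\begin{equation}\label{dual} \tr(r(\sigma)x(\sigma))=0\quad\text{for all }\sigma\in G_{F_\infty}. \end{equation}
Compare $\sigma$ with $\sigma'\sigma$, for $\sigma'$ in the kernel of $(r\bmod p^h,\epsilon)$. By (a), $p^\kappa x(\sigma')=0$. So $p^\kappa x$ is inflated from the image of $(r\bmod p^h,\epsilon)$. In this group $\gamma$ is central, and it acts on $W^*$ by $\epsilon(\gamma)$. Hence $p^{2\kappa}[x]=0$.

Let $\mathrm{Ob}$ be the group of pairs $(o,(o_v)_{v\in S\cup Q})$, where $o$ is a $W$-valued $2$-cocycle of $G_{F,S\cup Q}$ and $do_v=o|_{G_{F_v}}$, modulo the pairs $(d\beta,(\beta+x_v)_v)$ with $[x_v]\in L_v$. It is an extension of the group of locally trivial classes in $H^2(G_{F,S\cup Q},W)$ by the cokernel of
\[ H^1(G_{F,S\cup Q},W)\to\bigoplus_{v\in S\cup Q}H^1(F_v,W)/L_v. \]
By Poitou--Tate duality, both are dual to subquotients of the dual Selmer group. So $p^{h-1}\mathrm{Ob}=0$.

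A \emph{solution} modulo $p^jI$ will mean data as in the statement, including conjugating matrices at $S$, which agree with $r$ and the identity matrices modulo $p^hI$. For $j=2h$ we have the solution $r$, with $y_i=0$.

For $h\le j\le m$, the local parts of a solution lift modulo $p^{j+h}I$. At $S$ we lift the conjugating matrices. At $v_i$ we lift $y_i$ and $\Phi=r_M(\phi_i)$ arbitrarily: $1+y_i\Phi$ commutes with $\Phi$, and its order divides $q_{v_i}-1$ for large $M$. Changing these choices alters the local lifts by exactly the cocycles with class in $L_v$. The obstruction to lifting the solution modulo $p^{j+h}I$ is therefore an element of $\mathrm{Ob}$.

Now suppose that $j\ge2h$, and reduce the solution modulo $p^{j-h+1}I$. Its obstruction to lifting modulo $p^{j+1}I$ is $p^{h-1}$ times the previous one, so vanishes. Thus there is a solution modulo $p^{j+1}I$, and we conclude by induction.
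\end{proof}

\begin{lemma}\label{embed}
Let $K$ be totally real or CM, and let $f:G_K\to H$ and $\widetilde H\to H$ be continuous surjections, with $\widetilde H$ finite. If $K$ is totally real, suppose that the image of each complex conjugation lifts to an element of order at most $2$. Then over an admissible extension, $f$ lifts to a surjection onto $\widetilde H$. The same holds if $\widetilde H$ is a compact $p$-adic Lie group and $\widetilde H\to H$ has finite kernel.
\end{lemma}
\begin{proof}
Let $U$ be the open set of the regular representation of $\widetilde H$ on which the action is free. Let $X$ be the twist by $f$ of $U/\ker(\widetilde H\to H)$. A point of $X$ over an extension of $K$ gives a lift of $f$, and by Hilbert 90 every lift arises in this way. In particular $X$ has points at the archimedean places. For each element of $\widetilde H$, choose a degree one place where $f$ has an unramified lift sending Frobenius to that element. This defines a non-empty open set of local points. Apply (MB) to the Weil restriction of $X$ to $K^+$. The image of the resulting lift meets every conjugacy class, so is $\widetilde H$.

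For the last assertion, divide by an open normal subgroup which lies in the Frattini subgroup and meets the kernel trivially.
\end{proof}

\begin{prop}\label{approx}
Let $r_0,r_1:G_F\to\GL_n(\Qp)$ be geometric and irreducible on $G_{F_\infty}$. Suppose that $\bar r_0^{ss}\cong\bar r_1^{ss}$ and that $r_0|_{G_{F_v}}\sim r_1|_{G_{F_v}}$ for all finite $v$. Let $[\xi]\in H^1_f(F,\ad r_1)$. After scaling $\xi$ and making an admissible extension, there is an approximate family with the following properties.
\begin{enumerate}
\item $\Lambda$ is a subring of a smooth geometrically connected affinoid algebra $A$, and $I$ is the kernel on $\Lambda$ of a surjection $A\to E\times E[T]/(T^2)$.
\item $r\bmod I$ equals $r_I:=(r_0,(1+T\xi)r_1)$.
\item For $v\mid p$, $r_v$ defines a family over $A$ in the sense of \S\ref{local}.
\end{enumerate}
\end{prop}
\begin{proof}
Enlarging $E$, choose integral models with $r_0\equiv r_1$ and $\xi\equiv0$ modulo $\varpi^2$. Let $S$ contain the ramified places. For $v\in S$, Lemma \ref{tangent} gives a family $r_v$ over an algebra $A_v$, defined on an open subgroup of $G_{F_v}$ on which we may assume it is trivial modulo $p^2$. Let $A$ be the completed tensor product of the $A_v$ and $E\langle z\rangle$, with $z\mapsto(0,1+T)$.

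Let $\Lambda$ be the image of the power series ring over $\cO$ whose variables map to $\varpi z$, $\varpi z^2$, and the entries of $p^{-1}(r_v(g)-1)$ for finitely many topological generators $g$. Then each $r_v$ takes values in $1+pM_n(\Lambda)$. The values of $r_I$ lift to $\Gamma=\GL_n(\cO)(1+\varpi M_n(\Lambda))$. Any finitely generated subgroup of $\Gamma$ has finite image modulo each power of $p$. Since $\Lambda/I$ is flat, $I\cap p^j\Lambda=p^jI$.

We claim that some $\gamma\in G_F$ has $r_I(\gamma)$ scalar and $\epsilon(\gamma)\ne1$. The Lie algebra of the image of $(r_0,r_1,\epsilon)$ is a semisimple $G_F$-module, so has an invariant vector on which $d\epsilon\ne0$. Exponentiating gives a $\gamma$ which is central in this image, hence scalar under $r_0$ and $r_1$, with $\epsilon(\gamma)$ of infinite order. Let $\Xi=\xi(\ker(r_0,r_1,\epsilon))$. The cocycle relation shows that $\xi(\gamma)$ is invariant modulo $\Xi$. By semisimplicity, it is scalar modulo $\Q_p\Xi$. A power of $\gamma$, times a suitable element of the kernel, therefore proves the claim.

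By Burnside's theorem and Nakayama's lemma, the $\Lambda$-span of $r_I(G_{F_\infty})$ contains $p^{\kappa-1}M_n(\Lambda/I)$ for some $\kappa$. We also take $\kappa\ge v_p(\epsilon(\gamma)-1)$. Let $H$ be the image of $(r_I,\epsilon)$, and let $\widetilde H\subset\GL_n(\Lambda/p^{2h}I)\times\Z_p^\times$ be topologically generated by the following elements:
\begin{itemize}
\item lifts to $\Gamma\times\Z_p^\times$ of finitely many generators of $H$, including a scalar lift of the image of $\gamma$;
\item the elements $(1+\varpi fE_{ij},1)$, for all $i,j$ and finitely many generators $f$ of $I$.
\end{itemize}
Its image modulo $p^{2h}$ is finite, so the kernel of $\widetilde H\to H$ is finite. Lemma \ref{embed} gives a surjective lift $(r,\epsilon)$ to $\widetilde H$ over an admissible extension. Condition (b) is clear. Condition (a) holds because the span contains $\varpi IM_n$, and contains $p^{\kappa-1}M_n$ modulo $I$.

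Finally, make an admissible extension which kills the finite ramification of $r$ outside $S$, and makes $r|_{G_{F_v}}$ and $r_v$ trivial modulo $p^{2h}$ for $v\in S$. These agree modulo $I$, so they now agree modulo $p^{2h}I$.
\end{proof}

\section{Hecke algebras at Taylor--Wiles places}\label{hecke}

We now construct the automorphic counterpart of \eqref{TW}. Let $G=\prod_{i=1}^k\GL_n(F_{v_i})$, with standard maximal compact subgroup $U_0$ and Iwahori subgroup $\Iw$. Let $\Delta=\Iw/\Iw_1$ be the maximal $p$-power quotient of $\Iw$. The Hecke algebra of $(G,\Iw_1)$ receives commuting characters $t_{i,1},\dots,t_{i,n}$ of $F_{v_i}^\times$, corresponding to the coordinates of the diagonal torus \cite[\S2.2]{ACC}. We view them as characters of the Weil group. Put
\[ S_\infty=\cO\llbracket y_1,\dots,y_k\rrbracket,\qquad B_m=S_\infty/(p^m,(y)^m),\qquad\cW=S_n^k, \]
and let $e=\sum_{w\in\cW}w$.

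\begin{prop}\label{spherical}
Given $m$, put $m'=m+m\,v_p(|\cW|)$. Suppose that the $q_{v_i}$ are sufficiently close to $1$ in $\Z_p$. Let $\cI$ be an injective smooth $(\cO/p^{m'})[G]$-module, and let $B$ be a quotient of $B_m$.
\begin{enumerate}
\item The operators $t_{i,j}(\tau_i)(1+y_it_{i,j}(\phi_i))^{-1}$ make $\cI^{\Iw_1}\otimes B$ a free $B[\Delta]$-module. Its invariants $\cI_B$ carry an action of $\cW$, functorial in $\cI$.
\item The $B$-module $e\cI_B$ is free, and its formation commutes with passage to quotients of $B$. For $B=\cO/p^m$ it is $\cI^{U_0}/p^m$.
\end{enumerate}
\end{prop}
\begin{proof}
We first work over $B'=S_\infty/(p^{m'},(y)^m)$. Choose $d$ such that $(1+y_iX)^{p^d}=1$ in $B'[X]$, and assume that $q_{v_i}\equiv1$ modulo $p^{d+m'+1}$. The operators in (1) then define an action of $\Delta$. Modulo $(y)$ it is the usual action, for which the module is free since $\cI$ is injective. As $\cI^{\Iw_1}\otimes B'$ is $B'$-free, it is $B'[\Delta]$-free. So $\cI_{B'}$ is $B'$-free and commutes with base change.

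Let $\Iw'$ be the preimage of $\Delta^{p^d}$, so that $\cI_{B'}\subset\cI^{\Iw'}\otimes B'$. The Hecke algebra of $(G,\Iw')$ is presented by the braid relations and the relations
\[ T_s^2=qT_{s^2}+T_s\sum_{a\in\F_q^\times}T_{\alpha^\vee(a)} \]
(see \cite{Vig}). The sum is divisible by $(q-1)/p^d$, and $-1$ is a $p^d$-th power in $\F_q$. Modulo $p^{m'}$, this algebra is therefore the group algebra of
\[ \prod_i\bigl(F_{v_i}^\times/(\cO_{F_{v_i}}^\times)^{p^d}\bigr)^n\rtimes\cW, \]
and the $t_{i,j}$ are its coordinate characters. Hence $\cW$ permutes the equations defining $\cI_{B'}$. This proves (1).

Modulo $(y)$, the operator $e$ is the trace $\cI^{\Iw}\to\cI^{U_0}$ followed by the inclusion. Injectivity of $\cI$ implies that the trace is surjective and that $\cI^{U_0}$ is a free direct summand. For suitable decompositions of its source and target into free modules, $e$ is thus given on $\cI_{B'}$ by $\operatorname{diag}(1,D)$, with $D\equiv0$ modulo $(y)$.

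Let $\mathfrak b$ be the ideal generated by the entries of $D$. If $x$ lies in the second summand of the source, then $|\cW|Dx=e(ex)\in\mathfrak b\cdot\operatorname{im}e$. Projecting to the second summand of the target gives $|\cW|\mathfrak b\subset\mathfrak b^2\subset(y)\mathfrak b$. Thus $|\cW|^m\mathfrak b=0$, so $\mathfrak b\subset p^mB'$. Hence $D$ vanishes over $B_m$, which proves (2).
\end{proof}

\section{Patching}\label{patching}

\begin{theorem}\label{rigid}
Let $F,r_0,r_1$ be as in Proposition \ref{approx}. Suppose that $r_0$ belongs to a pure, regular, totally odd polarized weakly compatible system, and that the elements with distinct eigenvalues are dense in $r_0(G_{F_\infty})$. Then $r_1$ is potentially automorphic and $H^1_f(F,\ad r_1)=0$.
\end{theorem}

\subsection*{Start of the proof}
Fix $[\xi]\in H^1_f(F,\ad r_1)$ and apply Proposition \ref{approx}. Its conclusions persist under admissible extension, enlargement of $E$, and Tate twist. We may also enlarge $S$, taking unramified lifts at the new places.

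By (PA) and soluble base change, we may assume that $r_0=r_{\pi,\iota}$, where $\pi$ has Iwahori-fixed vectors at every finite place. We may also assume that each prime below $S$ splits in an imaginary quadratic subfield of $F$, and that $p$ splits completely in a subfield of $F^+$ of degree $8$. The representation $r_0$ is pure at every finite place \cite{Car}, and $r_0(G_{F_\infty})$ is enormous since its regular semisimple elements span $M_n(E)$. So $\pi$ satisfies the hypotheses of \cite[Theorem 4.1]{AHTW1}.

As in \S4 of that paper, twist $\pi$ by a suitable power of the norm, enlarge $S$, and fix a neat level $U$, hyperspecial outside $S$, at which $\pi$ has invariants. Let $Y_U$ be the locally symmetric space for $\GL_{n,F}$, and let $\cV$ be the integral coefficient system of the weight of $\pi$. Let $\fm$ be the maximal ideal of the Hecke algebra attached to $\bar r_0$. Let $U_1(Q)$ be obtained from $U$ by imposing level $\Iw_1$ at $Q$.

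Let $R_Q$ be the pseudodeformation ring of $\bar r_0$ for $G_{F,S\cup Q}$. Let $R_Q^{[a,b]}$ be its quotient defined by semistability above $p$ with weights in $[a,b]$ \cite[\S2.3]{NT}. We need the following weak form of the local-global compatibility used in \cite[\S4]{AHTW1}; the assertion at $p$ is proved in \cite{AHTW2}.

\begin{theorem}\label{LGC}
Fix $k$. There are integers $a\le b$ and $N_0$, and an unramified Hecke operator $\delta$ with non-zero eigenvalue on $\pi$, such that the following holds. Let $Q$ be a set of $k$ places of degree one, with distinct and sufficiently large residue characteristics congruent to $1$ modulo $p^m$, at which $r_0$ has distinct Frobenius eigenvalues. Let $\mathbf T$ be the algebra generated by the Hecke operators away from $S\cup Q$ and the $t_{i,j}$, acting on $H^*(Y_{U_1(Q)},\cV/p^m)_\fm$.

Then there is an ideal $J\subset\mathbf T$ with $(\delta J)^{N_0}=0$, and a continuous map $R_Q^{[a,b]}\to\mathbf T/J$. It takes characteristic polynomials of unramified Frobenius elements to Hecke polynomials, and takes $\tr\sigma$ to $\sum_jt_{i,j}(\sigma)$ for $\sigma\in W_{F_{v_i}}$.
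\end{theorem}

We may assume that $[a,b]$ contains the weights of $r_0$. Put $l_0=n[F^+:\Q]-1$. By Franke's theorem, as in the proof of \cite[Theorem 2.4.10]{ACC}, a system of Hecke eigenvalues in $H^*(Y_U,\cV)[1/p]$ with irreducible Galois representation occurs only in cuspidal cohomology. Its generalized eigenspace is thus an eigenspace, concentrated in an interval of degrees of length $l_0$.

Choose $\sigma_1,\dots,\sigma_k$ as in Proposition \ref{lift}, such that each $r_0(\sigma_i)$ has distinct eigenvalues. The argument following \eqref{dual} works equally for $r_0$ over $E$. Adding further such elements, we may therefore assume that the functionals $x\mapsto\tr(r_0(\sigma_i)x(\sigma_i))$ separate $H^1(G_{F,S},\ad r_0(1))$. Fix a Taylor--Wiles sequence.

By \cite[Lemma 2.13]{NT}, there is an integer $g$ and surjections
\[ R:=S_\infty\llbracket X_1,\dots,X_g\rrbracket\to R_{Q_M}\llbracket y_1,\dots,y_k\rrbracket. \]
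We take the image of each $X_j$ to be a coefficient of a Frobenius characteristic polynomial, minus its value at $r_0$. Thus $X_j$ corresponds to a Hecke operator $X_{M,j}$, and $r_0$ to the prime $\fp=(X,y)$. Let $\fr_M$ be the kernel of the map from $R$ to
\[ R_{Q_M}^{[a,b]}\llbracket y\rrbracket\big/\bigl(\tr(\phi_i^j(\tau_i-1-y_i\phi_i)):1\le i\le k,\ 0\le j<n\bigr). \]
We pass to subsequences without further comment. We may assume that the $\fr_M$ converge to an ideal $\fr$, in the sense that they eventually agree with it modulo each power of the maximal ideal.

Proposition \ref{lift} gives maps $R\to\Lambda/p^MI$, and these kill $\fr_M$. Indeed, $\Lambda$ is compact and embeds in the product of the residue fields of $A$. So each finite quotient of $r_v$, for $v\mid p$, is a subquotient of a lattice in a finite sum of fibres of $r_v$. In the limit we obtain
\[ \alpha:R/\fr\to\Lambda,\qquad\alpha(y_i)\in I. \]
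For $\sigma\in G_F$, let $f_\sigma\in R$ be a limit point of lifts of $\tr\sigma\in R_{Q_M}$. Then $\alpha(f_\sigma)\equiv\tr r_I(\sigma)$ modulo $I$.

\begin{lemma}\label{dimension}
The ring $(R/\fr)_\fp$ has embedding dimension at most $k-l_0$.
\end{lemma}
\begin{proof}
Let $W_m=\ad r_0\bmod p^m$, and normalize lengths so that $\cO/p$ has length $1$. It suffices to bound the length of $\operatorname{Hom}(\fp/(\fp^2+\fr_M),\cO/p^m)$ by $m(k-l_0)+O(1)$, for $M$ large in terms of $m$. This module has a bounded number of generators, so we may multiply it by a fixed power of $p$.

By \cite[\S2.3]{NT}, each element is then given by scalars $\dot y_i$ and a class $[x]\in H^1(G_{F,S\cup Q},W_m)$ which is torsion semistable above $p$ with weights in $[a,b]$. The matrix $x(\tau_i)-\dot y_ir_0(\phi_i)$ commutes with $r_0(\phi_i)$, and is orthogonal to its powers under the trace pairing. As $r_0(\phi_i)$ tends to the regular semisimple element $r_0(\sigma_i)$, this matrix is killed by a fixed power of $p$.

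It remains to bound the Selmer group defined by semistability above $p$, no condition at the rest of $S$, and $x(\tau_i)\in\cO\,r_0(\phi_i)$. Its dual Selmer group has bounded length, by the choice of the $\sigma_i$. Since $r_0$ is pure, its local groups $H^1_g$ and $H^1_f$ coincide. As in \cite[\S2]{NT}, the terms of the Greenberg--Wiles formula are, up to $O(1)$:
\begin{itemize}
\item $m$ from the global invariants;
\item $-mn^2[F^+:\Q]$ from the infinite places;
\item $mn(n-1)[F^+:\Q]$ from $S$;
\item at most $mk$ from $Q$.
\end{itemize}
Their sum is at most $m(k-l_0)$.
\end{proof}

\begin{lemma}\label{complex}
There is a bounded complex $C$ of finite free $S_\infty$-modules, with endomorphisms $X_1,\dots,X_g,\delta$ commuting up to homotopy, such that:
\begin{enumerate}
\item $C/(y)$ computes $H^*(Y_U,\cV)_\fm$, compatibly with $\delta$, and $X_j$ acts there as $\lim_MX_{M,j}$.
\item The $R$-module $H^*(C)$ is killed by $|\cW|(\delta f)^{N_1}$ for some $N_1$ and all $f\in\fr$.
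\end{enumerate}
\end{lemma}
\begin{proof}
Fix $m$, and take $M$ large. The cohomology of $\cV/p^{m'}$ at all levels at $Q_M$ is computed by the invariants of a complex $\cI^\bullet$ of injective smooth $G$-modules in non-negative degrees. The Hecke operators away from $S\cup Q_M$ act on this complex. Proposition \ref{spherical} gives a complex $e\cI^\bullet_{B_m}$ of free $B_m$-modules, with reduction $(\cI^\bullet)^{U_0}/p^m$ modulo $(y)$.

Since $\cO/p^{m'}$ is self-injective, $(\cI^\bullet)^{U_0}$ is homotopy equivalent to the finite cochain complex of $Y_U$. Over an Artinian local ring, any complex of free modules is the sum of a contractible complex and a minimal one. So $e\cI^\bullet_{B_m}$ is homotopy equivalent to a bounded minimal complex with finite ranks independent of $m$ and $M$. Take its summand at $\fm$, with the operators $X_{M,j}$ and $\delta$, and the identification of its reduction modulo $(y)$. Over each fixed $B_j$ there are finitely many possibilities for these data. A diagonal argument gives $C$ satisfying (1).

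Let $B=B_j$ and $f\in\fr_M$. The action in Proposition \ref{spherical}(1) gives a spectral sequence
\[ H^s(\Delta,H^t(Y_{U_1(Q)},\cV/p^j)_\fm\otimes B)\Rightarrow H^{s+t}(\cI_B^\bullet)_\fm. \]
The elements $t_{i,j'}(\tau_i)-1-y_it_{i,j'}(\phi_i)$ act as zero on the left. By Theorem \ref{LGC}, the image of $f$ in $\mathbf T\otimes B$ lies in the ideal generated by them and $J$. Hence $(\delta f)^{N_1}$ kills the abutment in degrees at most $\dim Y_U$, where $N_1=N_0(1+\dim Y_U)$. The composite $e\cI_B^\bullet\to\cI_B^\bullet\to e\cI_B^\bullet$ is multiplication by $|\cW|$. Letting $M$ and then $j$ tend to infinity gives (2).
\end{proof}

\subsection*{End of the proof}
Each system of Hecke eigenvalues in $H^*(Y_U,\cV)_\fm[1/p]$ gives a point of $R$, at which $f_\sigma$ is the trace of $\sigma$ in its Galois representation. So distinct systems give distinct points, and $\fp$ corresponds to $\pi$.

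Complete $S_\infty[1/p]$ at $(y)$, and take the summand of $C$ belonging to $\fp$. It is non-zero, it has amplitude at most $l_0$, and $\delta$ is invertible on it. By \cite[Lemma 6.2]{CG}, its cohomology has dimension at least $k-l_0$. By Lemma \ref{complex}(2), this cohomology is supported on $R/\fr$. Lemma \ref{dimension} now shows that $(R/\fr)_\fp$ is regular, and that its whole spectrum lies in the support of $H^*(C)$.

As $\Lambda$ is a domain, $\ker\alpha$ is a prime between $\fr$ and $\fp$. The support of the finite $R$-module $H^*(C)$ is closed, so it contains every prime containing $\ker\alpha$.

Since $A$ is smooth, the map $A\to E[T]/(T^2)$ lifts to $E\llbracket T\rrbracket$. Let $\alpha':R\to E\llbracket T\rrbracket$ be the composite with $\alpha$, and let $x_1$ be its reduction modulo $T$. Both kernels lie in the support. As $x_1(y_i)=0$ and $x_1(f_\sigma)=\tr r_1(\sigma)$, Nakayama's lemma shows that $r_1$ occurs in $H^*(Y_U,\cV)[1/p]$. It is irreducible, so it is cuspidal automorphic, and the $X_j$ act by the scalars $x_1(X_j)$ on its generalized eigenspace $H_1$.

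Let $C'$ be a minimal model of the summand of $C\otimes_{S_\infty,\alpha'}E\llbracket T\rrbracket$ belonging to $x_1$. Since $\alpha'(y_i)\in(T^2)$, the complex $C'/T^2$ is homotopy equivalent to $H_1\otimes E[T]/(T^2)$ with zero differentials, compatibly with the $X_j$. Both complexes are minimal, so they are isomorphic, and homotopic endomorphisms of them are equal. Thus the matrix of $X_j$ on $C'$ is congruent to the scalar $x_1(X_j)$ modulo $T^2$.

On the other hand, $\ker\alpha'$ lies in the support. By Nakayama's lemma again, $\alpha'(X_j)$ is an eigenvalue of $X_j$ on $H^*(C'[1/T])$. Hence $\alpha'\equiv x_1$ modulo $T^2$. Evaluating at $f_\sigma$, we find that $(1+T\xi)r_1$ has constant trace. As $r_1$ is absolutely irreducible, $[\xi]=0$. This proves Theorem \ref{rigid}.\qed

\section{The main theorem}\label{main}

We need two auxiliary representations. In the next two lemmas $F$ is an imaginary CM field, and ``automorphic'' means attached to a polarizable, regular algebraic, cuspidal automorphic representation.

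\begin{lemma}\label{rho0}
Let $\rho$ be geometric and regular of rank $n\ge2$, and Hodge symmetric with $w=n-1$. Suppose that its monodromy operators at conjugate places have the same Jordan type. After an admissible extension, there is an automorphic $\rho_0$ which has the same type as $\rho$ at every finite place, and whose algebraic monodromy group contains $\SL_n$.
\end{lemma}
\begin{proof}
Fix a large prime $l\ne p$ above which $F$ and $\rho$ are unramified. Let $\mathcal G_n$ be the group of \cite[\S1.1]{BLGGT}. By Lemma \ref{embed}, we may assume given $\bar r:G_{F^+}\to\mathcal G_n(\F_l)$ of multiplier $\bar\epsilon_l^{1-n}\delta_{F/F^+}^n$, with $\bar r(G_F)\supset\SL_n(\F_l)$ and $\zeta_l\notin F$.

Let $S$ consist of the places above $lp$ and those where $\rho$ ramifies. After a further extension, $F/F^+$ and $\bar r$ are unramified at all finite places, and the places of $S$ are split over $F^+$. We can also arrange that $\bar r$ is trivial at each $v\in S$, and has a local lift of the following kind:
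\begin{itemize}
\item for $v\mid l$, a sum of crystalline characters with the weights of $\rho$, transported by an isomorphism $\Qp\cong\overline\Q_l$;
\item for $v\nmid l$, a generic semistable representation with the Jordan type of $\rho$ at $v$.
\end{itemize}
Our symmetry hypotheses allow these choices to be conjugate self-dual. By \cite[Theorems 4.3.1 and 4.5.1]{BLGGT}, there is a global lift on the same local components, unramified outside $S$, which becomes automorphic over an admissible extension. It is then generic at every place, so has the prescribed Jordan types \cite[Lemma 1.3.4]{BLGGT}. Let $\rho_0$ be its $p$-adic companion. It has the required types by \cite{Car}.

The $l$-adic monodromy group contains $\SL_n$, because $\ad^0\bar r$ is irreducible and the weights are distinct. Characteristic polynomials of Frobenius do not depend on the prime. So the identity component of the $p$-adic group, together with the scalars, has rank $n$, and is a Levi subgroup. If it were proper, then over a finite extension $\rho_0$ would have a subrepresentation of some rank $0<j<n$. Its determinant comes from an algebraic Hecke character. By the Chebotarev theorem, the value of the corresponding $l$-adic character would always be an eigenvalue on the $j$-th exterior power. Taking commutators, every element of $\SL_n$ would have the eigenvalue $1$ on $\wedge^j$, which is false.
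\end{proof}

\begin{lemma}\label{regular}
Let $L/F^+$ be a finite Galois extension containing $F$, let $S$ be a finite set of places, and let $d\ge1$. After an admissible extension, there is an automorphic representation $s$ such that:
\begin{enumerate}
\item The Brauer character of $\bar s$ vanishes on each $p$-regular element acting non-trivially on $L$.
\item At each embedding, the Hodge--Tate weights of $s$ differ by more than $d$.
\item At some place $v_0\nmid p$ not above $S$, inertia acts unipotently, with a single Jordan block.
\end{enumerate}
\end{lemma}
\begin{proof}
For even $m$ with $p\nmid m+1$, let $V$ be the rank $m$ Dwork local system on the $t$-line \cite[\S1]{HSBT}. Its fibres form pure compatible systems with weights $0,\dots,m-1$, symplectic with multiplier $\epsilon^{1-m}$. They satisfy (3) if $v_0(t)<0$ and $v_0\nmid p(m+1)$.

The local system descends to the line with coordinate $z=t^{-m-1}$. There the local monodromy is unipotent at $0$, a transvection at $1$, and has characteristic polynomial $(X^{m+1}-1)/(X-1)$ at $\infty$. We determine the monodromy modulo $p$ (compare \cite{GHK}). The characteristic polynomials at $0$ and $\infty$ are coprime, so by Levelt's theorem $V/p$ is absolutely irreducible and is determined geometrically by these data. The monodromies at $0$ and $\infty$ have coprime orders. Hence the group is generated by conjugates of the transvection, and is unchanged on the $t$-line. Put $\Gamma=\operatorname{Gal}(L/F^+)$.

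If $p$ is odd, the monodromy group is $\mathrm{Sp}_m(\F_p)$ by \cite{McL}. Take $m=2p|\Gamma|$, and let $D$ be the sum of $p$ copies of $\F_p[\Gamma]$. The variety of symplectic isomorphisms $V_t/p\cong D\oplus D^\vee(1-m)$ is geometrically connected. It has real points, since all anti-symplectic involutions are conjugate under $\mathrm{Sp}_m(\F_p)$.

If $p=2$, let $\Omega_0$ be the union of a point and some copies of $\Gamma/\Gamma_2$, where $\Gamma_2$ is a Sylow $2$-subgroup. Choose their number so that $|\Omega_0|\ge4$ is a power of $2$. Put $\Omega=\Omega_0\times\operatorname{Gal}(F/F^+)$ and $m=|\Omega|-2$. Consider the roots of
\[ X^{m+2}-(m+2)zX+(m+1)z. \]
Their local monodromies at $0,1,\infty$ are an $(m+2)$-cycle, a transposition and an $(m+1)$-cycle, and generate $S_{m+2}$. By Levelt's theorem, $V/2$ is geometrically the module of sum-zero $\F_2$-valued functions on the roots, modulo constants. The isomorphism is unique, so it is Galois equivariant. The variety of bijections between the roots and $\Omega$ is geometrically connected. It has real points, since complex conjugations act freely on $\Omega$ and there are no real roots for $t>1$. A non-trivial element of $\Gamma$ of odd order fixes exactly two points of $\Omega$, so has Brauer character $0$ on this module.

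In either case (MB) gives a fibre $s_0$ satisfying (1) and (3). It is irreducible. Indeed, a subrepresentation of rank $j$ has Frobenius eigenvalues $\beta,\beta q,\dots,\beta q^{j-1}$ at $v_0$, with $\beta$ independent of $j$. Its determinant comes from a Hecke character of weight $j(m-1)$. Comparison with the case $j=m$ forces $j=0$ or $m$.

It remains to change the weight. By (PA), soluble base change and \cite{Lab}, we may assume that $s_0$ comes from an eigenform of weight $0$ on a definite unitary group, split at $v_0$ and above $p$, with Iwahori level at $v_0$. Fix a weight satisfying (2), and an integer $j$. At sufficiently small level at $p$, its coefficient system is trivial modulo $p^j$. The Hecke algebra in this weight, localized at $\bar s_0$, therefore maps to $\cO/p^j$, carrying its pseudocharacter to $\tr s_0$.

This Hecke algebra is reduced and $\cO$-flat. Let $\tau$ generate the pro-$p$ inertia at $v_0$. If no point of the algebra satisfied (3), its pseudocharacter would vanish on $g(\tau-1)^{m-1}$ for all $g\in G_F$. The same would then hold for $\tr s_0$ modulo $p^j$, which is false for large $j$ because $s_0$ is irreducible. So some point $s$ satisfies (3). It is semisimple and indecomposable, hence irreducible, and so has cuspidal base change.
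\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The case $n=1$ is the finiteness of the class group, so let $n\ge2$.

We first reduce to the situation of Lemma \ref{rho0}. Suppose that $F$ is imaginary and $F\not\subset F^+_\infty$. Let $\psi$ be a geometric character with a large weight $M$ on a CM type and weight $0$ on its complement. Then $\rho^+=\operatorname{Ind}_{G_F}^{G_{F^+}}(\rho\otimes\psi)$ is regular and Hodge symmetric. It is irreducible over $F_\infty^+$. Otherwise $\rho\otimes\psi$ and its conjugate would differ by a character of $\operatorname{Gal}(F_\infty/F)$, which has parallel weights, and this is impossible for large $M$. Since $\operatorname{Ind}\ad\rho$ is a summand of $\ad\rho^+$, we may replace $\rho$ by $\rho^+$.

If $F$ is totally real, we restrict to a quadratic CM extension which does not change the image of $(\rho,\epsilon)$. The Jordan types at conjugate places then agree. In the remaining case they agree by (3). Finally, a twist makes $w=n-1$.

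Take $\rho_0$ as in Lemma \ref{rho0}. Then take $s$ as in Lemma \ref{regular}, where $L$ splits $\bar\rho$ and $\bar\rho_0$, the set $S$ contains the ramified places, and $d$ bounds the differences between the weights of $\rho$. The representations $\rho\otimes s$ and $\rho_0\otimes s$ are regular, and have the same types everywhere. Their reductions have the same Brauer character.

Let $H$ be the Zariski closure of the image under $s$ of the normal subgroup generated by a small open subgroup of inertia at $v_0$. It is connected and reductive, and contains a regular unipotent element of the general linear group. So its principal $\SL_2$ acts irreducibly. This normal subgroup lies in $G_{F_\infty}$ and acts trivially on $\rho$ and $\rho_0$, so both tensor products are irreducible over $F_\infty$. By the conjugacy of principal $\SL_2$'s and Schur's lemma, we also have $s(G_F)\subset\mathbf G_mH$.

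Choose a quadratic CM extension $F'/F$, with automorphism $\sigma$, in which no place above $p$ splits. We require it to ramify at a place where $\rho,\rho_0,s,\epsilon$ do not. Choose a geometric character $\psi$ of $G_{F'}$ with $\psi\psi^c=1$ and weights $\pm M$, opposite at the two embeddings above each embedding of $F$. We require $\psi/\psi^\sigma$ to ramify at another such place. Put $u=\operatorname{Ind}_{G_{F'}}^{G_F}\psi$, and
\[ r_0=\rho_0\otimes s\otimes u,\qquad r_1=\rho\otimes s\otimes u. \]
We check the hypotheses of Theorem \ref{rigid} for large $M$.

The semisimplified reductions agree. Both representations are irreducible over $F_\infty$, since the inertia groups at the two new places together act irreducibly on $u$ and trivially on the other factors. They are equivalent at every finite place by Theorem \ref{connect}; here the signs of the weights of $\psi$ are balanced at each place above $p$, because $\sigma$ fixes that place. The representation $r_0$ is regular, and belongs to a tensor product of pure, totally odd polarized compatible systems.

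Finally, since $u$ has soluble image, the projective monodromy group of $r_0|_{G_{F_\infty}}$ contains the image of $\SL_n\times H$. Each coset of this subgroup on which $u$ is non-scalar contains elements with distinct eigenvalues. Such cosets are dense, because $\psi/\psi^\sigma$ has non-parallel weights and hence infinite order on $G_{F'_\infty}$. So the elements with distinct eigenvalues are dense in $r_0(G_{F_\infty})$.

Theorem \ref{rigid} gives $H^1_f(F,\ad r_1)=0$. As $\ad\rho$ is a direct summand of $\ad r_1$, we conclude that $H^1_f(F,\ad\rho)=0$.
\end{proof}

\end{document}
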